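\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\Sh}{Sh}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}
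\newcommand{\cP}{\mathcal{P}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cY}{\mathcal{Y}}
\newcommand{\frg}{\mathfrak{g}}\newcommand{\frh}{\mathfrak{h}}\newcommand{\frs}{\mathfrak{s}}
\newcommand{\ffrm}{\mathfrak{m}}\newcommand{\frn}{\mathfrak{n}}
\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bq}{\mathbf{q}}\newcommand{\bK}{\mathbf{K}}

\title{On the Galois representations which occur in the cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $L$ be a totally real or CM field. To a regular algebraic cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb{A}_L)$ is attached a compatible system of Galois representations $r_{p,\iota}(\pi)$. When $\pi$ is conjugate self-dual up to twist, these can usually be found in the \'etale cohomology of a Shimura variety. In general they are constructed by $p$-adic approximation \cite{HLTT,Sch15}, and the introduction to \cite{HLTT} records the expectation, due to Clozel and Harris, that no Shimura variety can contain them.

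Johansson and Thorne \cite{JT} showed that induced representations give counterexamples to the literal statement. They proposed instead that every \emph{strongly irreducible} subquotient of the cohomology (one which remains irreducible on all open subgroups) is conjugate self-dual up to twist. They deduced this from Kottwitz's conjectural description of intersection cohomology, together with a conjecture attaching Galois representations to Arthur parameters. For Shimura data of abelian type a large part of Kottwitz's programme has been carried out (see \cite{Mor10,KSZ}). For the others, which include those of types $E_6$ and $E_7$, one has no moduli interpretation to start from.

In this paper we prove the assertion of Clozel and Harris, in its corrected form, for all Shimura data and without assuming any conjecture.

Let $\cD$ be a finite collection of Shimura varieties equipped with algebraic local systems. Consider their $p$-adic \'etale cohomology, their cohomology with compact support, and the intersection cohomology of their minimal compactifications. We write $\cS_p(\cD)$ for the class of semisimple Galois representations obtained from these by taking subquotients, sums, tensor products, duals and twists by characters, allowing finite extensions of the base field (see \S\ref{sec_odd}). A representation is \emph{of Shimura origin} if it lies in $\cS_p(\cD)$ for some $\cD$.

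\begin{theorem}\label{thm_A}
Let $L$ be a totally real or CM field, let $p$ be any prime, and let $\rho:\Gamma_L\to\GL_n(\Qp)$ be a strongly irreducible member of a compatible system. If $\rho$ is of Shimura origin, then $\rho^c\cong\rho^\vee\otimes\chi$ for some character $\chi$.

In particular, if $r_{p,\iota}(\pi)$ is strongly irreducible and not conjugate self-dual up to twist, then it does not occur in the cohomology of any Shimura variety.
\end{theorem}

This follows from a structure theorem which applies to all subquotients. For a semisimple representation $\rho$ of $\Gamma_F$, let $\frh(\rho)$ be the derived Lie algebra of the Zariski closure of the image of $\Ind_{\Gamma_F}^{\Gamma_\Q}\rho$. The group $\Gamma_\Q$ acts on it.

\begin{theorem}\label{thm_B}
Fix $\cD$ as above.
\begin{enumerate}
\item For all but finitely many primes $p$, and every $\rho\in\cS_p(\cD)$, there exist a semisimple Lie algebra $\frg$ over $\Qp$, a continuous homomorphism $\psi:\Gamma_\Q\to\Aut(\frg)$, and a $\Gamma_\Q$-equivariant embedding of Lie algebras $\frh(\rho)\to\frg$, such that
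\begin{itemize}
\item $\psi$ is pure of weight $0$ and crystalline at $p$;
\item $\psi(c)$ is a Chevalley involution;
\item the Hodge--Tate cocharacter of $\psi$ is regular.
\end{itemize}
In particular, the Hodge--Tate cocharacter is regular in $\frh(\rho)$.
\item For a set of primes $p$ of positive density, and every $\rho\in\cS_p(\cD)$, complex conjugation acts on $\frh(\rho)$ in the outer class of a Chevalley involution. For these $p$, every strongly irreducible $\rho\in\cS_p(\cD)$ over a totally real or CM field is conjugate self-dual up to twist.
\end{enumerate}
\end{theorem}

The homomorphism $\psi$ is an unconditional substitute for the parameter whose existence is assumed in \cite{JT}. Its regularity gives a second obstruction, which applies also to self-dual representations.

\begin{corollary}\label{cor_C}
Let $A$ be an abelian variety over a number field whose $p$-adic Tate module is of Shimura origin for some $p$. Then for each simple factor $A'$ of $A_{\Qb}$, the algebra $\End(A')\otimes\Q$ contains a field of degree at least $\dim A'$. If $A$ is an elliptic curve, then $A_{\Qb}$ is isogenous to its complex conjugate.
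\end{corollary}

Thus no Shimura variety has in its cohomology an abelian surface with $\End(A_{\Qb})=\Z$, or an elliptic curve with $j$-invariant $1/(2+i)$. We do not prove the second part of Theorem \ref{thm_B} for all primes. For a representation not known to lie in a compatible system, passing from (1) to (2) at a general prime is an instance of \cite[Principle 2.6]{JT}, which we do not establish.

The proof does not compute the cohomology and uses no trace formula. It is well known that the Taylor--Wiles method depends on a numerical coincidence, which holds for odd and regular representations (see \cite{CHT,CG}). We turn this around. Adding $m$ Taylor--Wiles primes to the level puts a given subquotient into a family of dimension $m$. Galois cohomology shows that so large a family can exist only if the coincidence holds. The monodromy group may grow in the family, so we first pass to a family in which it is as large as possible. This is the source of $\frg$.

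Several of the techniques are borrowed. We patch with ultrafilters as in \cite{Sch18}, work at a point of characteristic $0$ as in \cite{Pan,NT}, and use parahoric level at Taylor--Wiles primes as in \cite{Tho,Whi}. At these primes we need a congruence relation. For data of abelian type such relations are proved in \cite{DHKZ}. We prove what we need in general by restricting to the ordinary locus, following the idea of Faltings--Chai and Wedhorn \cite{FC,Wed} (see also \cite{Lee}). This relies on the integral models of Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY}. The treatment of the boundary is a crude form of Morel's argument in \cite[\S6]{JT}.

In \S\ref{sec_odd} we collect some group theory. In \S\ref{sec_shimura} we reduce to the interior cohomology and recall what is known about Shimura varieties at large primes. The congruence relation is proved in \S\ref{sec_congruence}, and the families are constructed in \S\ref{sec_families}. The Galois cohomology calculation occupies \S\ref{sec_count}. In \S\ref{sec_proofs} we deduce the results stated above.

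\subsection{Notation}

Number fields are subfields of $\Qb\subset\mathbb{C}$. We write $\Gamma_F$ for the absolute Galois group of $F$, $c$ for complex conjugation, and $\epsilon$ for the $p$-adic cyclotomic character. A \emph{constituent} is an irreducible subquotient over an algebraically closed field. The \emph{monodromy group} of a representation is the Zariski closure of its image. Reductive groups may be disconnected.

A \emph{compatible system} is a family of semisimple representations $\rho_\lambda$ of $\Gamma_F$, indexed by the finite places of a number field, with the following property. Outside a fixed finite set of places and the residue characteristic of $\lambda$, $\rho_\lambda$ is unramified, and the characteristic polynomials of Frobenius have coefficients in that number field and are independent of $\lambda$. The rank and the semisimple rank of the monodromy group are then independent of $\lambda$, by theorems of Serre and Hui \cite[Theorem 3.19, Remark 3.22]{Hui}.

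Shimura data $(G,X)$ are as in \cite{Del79}, and levels $K$ are neat. We regard $Y=\Sh_K(G,X)$ as a scheme over $\Q$, so its geometric \'etale cohomology is a representation of $\Gamma_\Q$, induced from the reflex field. An algebraic local system is the sheaf attached to an algebraic representation $\tau$ of $G$ which is trivial on $Z(G)(\Q)\cap K$. We write $j:Y\to Y^{\min}$ for the minimal compactification.

\section{Odd and regular Galois representations}\label{sec_odd}

Let $\frg$ be a semisimple Lie algebra over $\Qp$. By a theorem of Cartan, an automorphism $\theta$ with $\theta^2=1$ satisfies
\begin{equation}\label{eq_cartan}
\dim\frg^\theta\geq\tfrac12(\dim\frg-\rank\frg).
\end{equation}
Equality holds if and only if $\theta$ is a Chevalley involution, that is, acts as $-1$ on some Cartan subalgebra.

\begin{definition}
A continuous homomorphism $\psi:\Gamma_\Q\to\Aut(\frg)$ is \emph{odd} if $\psi(c)$ is a Chevalley involution, and \emph{weakly odd} if $\psi(c)$ differs from one by an inner automorphism. It is \emph{regular} if it is Hodge--Tate at $p$ and the weight $0$ has multiplicity $\rank\frg$.
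\end{definition}

We apply these terms also to $\frh(\rho)$, with its action of $\Gamma_\Q$.

Let $\rho_1,\dots,\rho_m$ be representations of $\Gamma_\Q$. A semisimple representation $\rho$ of $\Gamma_F$ is \emph{generated} by them if, on some open subgroup, each constituent of $\rho$ is a twist by a character of a constituent of a tensor product of copies of the $\rho_i$ and their duals. The class $\cS_p(\cD)$ consists of the representations generated by the cohomology groups listed in the introduction.

\begin{lemma}\label{lem_generated}
Suppose that $\rho$ is generated by semisimple representations $\rho_1,\dots,\rho_m$. Then each minimal $\Gamma_\Q$-stable ideal of $\frh(\rho)$ is equivariantly isomorphic to an ideal of some $\frh(\rho_i)$.
\end{lemma}
\begin{proof}
Let $\frh=\frh(\Ind\rho\oplus\bigoplus\rho_i)$. Twisting does not change the action of $\frh$, so the $\frh$-module $\Ind\rho$ lies in the tensor category generated by the $\rho_i$. Hence $\frh$ embeds in $\prod\frh(\rho_i)$. It surjects onto each factor and onto $\frh(\rho)$.
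\end{proof}

\begin{lemma}\label{lem_selfdual}
Let $L$ be totally real or CM, and let $\rho$ be a strongly irreducible representation of $\Gamma_L$. If $\rho^c$ and $\rho^\vee$ are isomorphic as $\frh(\rho)$-modules, then $\rho^c\cong\rho^\vee\otimes\chi$ for a character $\chi$. This is the case if $\frh(\rho)$ is weakly odd.
\end{lemma}
\begin{proof}
Both $\frh(\rho)$-modules are irreducible, so $\Hom_{\frh(\rho)}(\rho^\vee,\rho^c)$ is a line. Let $\chi$ be the character by which $\Gamma_L$ acts on it. The last assertion holds because a Chevalley involution takes each module to its dual.
\end{proof}

We will need to specialize representations of an abstract group $\Gamma$. In this context $\frh(\rho)$ denotes the derived Lie algebra of the monodromy group. Let $B$ be an integrally closed domain containing $\Qp$, with algebraically closed fraction field $\bK$. Let $\rho:\Gamma\to\GL_n(\bK)$ be semisimple with traces in $B$. After conjugation, its monodromy group $H$ is defined over $\Qp$.

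\begin{lemma}\label{lem_specialize}
Let $u:B\to\Omega$ be a $\Qp$-algebra homomorphism to an algebraically closed field. There is a semisimple homomorphism $\rho_u:\Gamma\to H(\Omega)$, unique up to $H^\circ$-conjugacy, such that
\[ f(\rho_u(\gamma_1),\dots,\rho_u(\gamma_m))=u\bigl(f(\rho(\gamma_1),\dots,\rho(\gamma_m))\bigr) \]
for all $f\in\Qp[H^m]^{H^\circ}$ and $\gamma_i\in\Gamma$. In particular $\frh(\rho_u)$ is a subalgebra of $\frh(\rho)$ (with scalars changed to $\Omega$), and $\rho$, $\rho_u$ induce the same map to $\pi_0(H)$.
\end{lemma}
\begin{proof}
The map $H^m/\!/H^\circ\to\GL_n^m/\!/\GL_n$ is finite \cite{Vin}, so the values of $f$ lie in $B$. Applying $u$ gives an $H$-pseudocharacter over $\Omega$, and this comes from a unique semisimple homomorphism by \cite[Proposition 11.7]{Laf}.
\end{proof}

\section{Shimura varieties at large primes}\label{sec_shimura}

We call $(G,X,K,\tau)$ \emph{standard} if $G^{\mathrm{der}}$ is simply connected, the weight cocharacter is defined over $\Q$, the centre is compact over $\mathbb{R}$ modulo the image of the weight, and $\tau$ is an irreducible representation over $\Q$. The tower of Shimura varieties over $Y$ is then a $K$-torsor. We write $\LL$ for the $p$-adic sheaf attached to $\tau$, and $w$ for its weight. We write $H^i_c$, $H^i$, $IH^i$ and $H^i_\partial$ for the geometric cohomology of $j_!\LL$, $Rj_*\LL$, $j_{!*}\LL$ and the cone of $j_!\LL\to Rj_*\LL$, respectively. A constituent of $H^*_c$ is \emph{interior} if it is not a constituent of $H^*_\partial$.

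\begin{proposition}\label{prop_reduction}
Given $\cD$, there is a finite collection of standard quadruples whose interior constituents generate $\cS_p(\cD)$ for every $p$.
\end{proposition}
\begin{proof}
Every connected Shimura datum with simply connected group comes from a standard datum \cite[\S8]{Mil}. So each geometric component of a stratum of a minimal compactification is covered by a component of a standard Shimura variety.

Call a lisse sheaf on a stratum \emph{automorphic} if, on such covers and over some number field, it is a successive extension of twists by Galois characters of algebraic local systems with $\tau$ absolutely irreducible. These local systems are geometrically irreducible, and two arithmetic structures on a geometrically irreducible sheaf differ by a character. Hence all algebraic local systems are automorphic, and the class is stable under subquotients, extensions, and direct image along congruence covers.

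Pink's theorem \cite[Theorem 5.3.1]{Pin} says that on a standard Shimura variety the sheaves $R^ij_*\LL$ are given on each boundary stratum by algebraic representations. Applying it to covers of the strata, we see that the direct image of an automorphic sheaf from any stratum has automorphic cohomology sheaves on all strata. The same is then true of an intermediate extension, which is built from direct images and truncations.

It follows that $\cS_p(\cD)$ is generated by the groups $H_c^*$ of finitely many standard quadruples. It follows also that for each of these, $H^*_\partial$ is generated by the groups $H^*_c$ of standard quadruples of smaller dimension. The quadruples which arise are determined by group theory and do not depend on $p$. We conclude by induction on the dimension.
\end{proof}

From here until the end of \S\ref{sec_count} we fix a standard quadruple. If $d=\dim Y$ is zero then $\frh(\rho)=0$ for every constituent $\rho$, so we assume $d>0$.

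Spreading out gives a finite set of primes $S$ and a smooth model $\cY$ over $\Z[1/S]$ with ample canonical bundle, which is the complement of a relative normal crossings divisor in a smooth projective scheme. We use the following results of \cite[\S\S1.1, 1.2, 1.4]{MY}; see also \cite{BST,KP}. After enlarging $S$, for each $q\notin S$ the level is hyperspecial at $q$, and at each place of the reflex field above $q$:
\begin{enumerate}
\item[(a)] The covers of $Y$ obtained by shrinking the level away from $q$ extend to finite \'etale covers of $\cY_{\Z_q}$.
\item[(b)] The $q$-adic completion of $\cY$ has a formally \'etale map to the stack of $(G,-\mu)$-apertures, where $\mu$ is the Hodge cocharacter. Its \'etale realization is the canonical $G(\Z_q)$-local system. The induced maps to the stacks of truncated apertures and of $G$-zips are smooth.
\item[(c)] A point of $Y$ over a finite extension of $\Q_q$ extends to $\cY$ if and only if its $q$-adic Galois representation is potentially crystalline.
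\item[(d)] The $\mu$-ordinary locus is open and dense in the special fibre. Each of its points over a finite field $\kappa$ lifts to a special point of $\cY(W(\kappa))$.
\end{enumerate}

\begin{proposition}\label{prop_pure}
The weights of $H^i_c$ are at most $i+w$, and those of $H^i$ are at least $i+w$. A constituent of $H^i_c$ of weight $i+w$ is a constituent of $IH^i$. As $p$ varies, the semisimplifications of the $IH^i$ form a compatible system with coefficients in $\Q$, pure of weight $i+w$.
\end{proposition}
\begin{proof}
By (d) and the reciprocity law at special points, the sheaves $\LL$ are compatible and pure of weight $w$ on the $\mu$-ordinary locus. They are then pure on the whole special fibre \cite[1.8.10]{Del80}, and their intermediate extensions are compatible by Gabber's theorem \cite{Fuj}.

The formation of $Rj_*\LL$ and $j_{!*}\LL$ commutes with reduction modulo $q\neq p$, for $q$ outside a finite set independent of $p$. To see this, spread out toroidal compactifications of covers of the strata; all the sheaves involved are tame along their boundaries, by Abhyankar's lemma. The assertions now follow from \cite{Del80}. For the second sentence, note that the kernel of $H^i_c\to IH^i$ has weights less than $i+w$.
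\end{proof}

\begin{proposition}\label{prop_crystalline}
There is an integer $h$ with the following property. For all sufficiently large $p$, and each level $K'\subset K$ which is hyperspecial at $p$, the representation $H^*_c(\Sh_{K'}(G,X)_{\Qb},\LL)$ is crystalline at $p$ with Hodge--Tate weights in $[-h,h]$.
\end{proposition}
\begin{proof}
Each geometric component of $Y$ is covered by a product $Z$ of congruence quotients for the $\Q$-simple factors of $G^{\mathrm{der}}$. Spread out $Z$, a normal crossings compactification, the map to $Y$, and a special point $z\in Z$.

For large $p$, the sheaf $\LL$ on $Z_{\Qp}$ is a direct summand of a sheaf $\mathbb{M}$ attached to a logarithmic Fontaine--Laffaille module over an unramified base, with weights bounded independently of $p$. It suffices to check this for an irreducible representation of a simple factor. In real rank at least $2$, the local systems are cohomologically rigid, and this is the theorem of Esnault and Groechenig \cite[Appendix]{PST}; see also \cite{EG} and \cite[\S5]{HKKP}. A factor of real rank $1$ is of type $A$, so is the derived group of a datum of Hodge type \cite[2.3.10]{Del79}. In this case we use tensor powers of the Tate module of the universal abelian scheme \cite[Ch.~VI]{FC}.

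By (a) and Abhyankar's lemma, the cover $Z'\to Z$ of level $K'$ extends to a Kummer \'etale cover of the integral compactification. A toric blow-up makes this smooth with relative normal crossings boundary. Faltings's comparison theorem \cite[Theorem 5.3]{Fal89} now shows that $H^*_c(Z'_{\Qp},\mathbb{M})$ is crystalline with bounded weights, once $p$ is large compared to $d$ and the weights of $\mathbb{M}$.

The space $D$ of homomorphisms $\mathbb{M}\to\LL$ on $Z_{\Qp}$ is a subrepresentation of $\mathbb{M}_z^\vee\otimes\LL_z$, so it is also crystalline with bounded weights. The map $D\otimes H^*_c(Z'_{\Qp},\mathbb{M})\to H^*_c(Z'_{\Qp},\LL)$ is equivariant and surjective, and the proposition follows.
\end{proof}

Let $\mathsf{E}_p$ be the semisimplification of $\bigoplus_i\End(IH^i)$, a representation over $\Q_p$ which is pure of weight $0$. Let $H_p$ be its monodromy group. By a theorem of Serre \cite[Proposition 6.14]{LP}, the preimage of $H_p^\circ$ is $\Gamma_F$ for a Galois number field $F$ independent of $p$.

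\begin{lemma}\label{lem_frobenius}
There is a Frobenius element $\phi_0\in\Gamma_F$ with the following property for all large $p$. Let $T_p\subset H_p^\circ$ be a maximal torus over $\Q_p$ containing the semisimple part of $\phi_0$. Then distinct weights of $T_p$ on $\mathsf{E}_p$ take distinct values on $\phi_0$, and the value of a non-zero weight is not a root of unity.
\end{lemma}
\begin{proof}
The number of distinct weights is the largest number of distinct eigenvalues of an element of $H_p^\circ$. It is attained on a set of Frobenius elements of density one, so is independent of $p$. Choose $\phi_0$ attaining it, and so close to $1$ at one auxiliary prime that it has no non-trivial root of unity as an eigenvalue. Since $0$ is a weight, $\phi_0$ has the required property.
\end{proof}

\begin{lemma}\label{lem_residual}
Fix $D\geq1$, and let $p$ be sufficiently large. Let $\psi$ be a constituent of $\mathsf{E}_p$ with infinite image, which is crystalline with weights in $[-2h,2h]$. Then there exists $\gamma\in\ker\epsilon$ such that $\overline\psi(\gamma)$ has an eigenvalue which is not a $D$-th root of unity.
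\end{lemma}
\begin{proof}
Suppose not, and take $\overline\psi$ semisimple. Passing to prime-to-$p$ parts of elements, we see that all eigenvalues on $\ker\overline\epsilon$ are $D$-th roots of unity. By Burnside's argument, $\overline\psi(\ker\overline\epsilon)$ has order bounded independently of $p$. The quotient of $\overline\psi(\Gamma_\Q)$ by this group is cyclic, so the centre of $\overline\psi(\Gamma_\Q)$ has bounded index. Using the transfer, we find $D'$ independent of $p$ such that $\gamma\mapsto\overline\psi(\gamma)^{D'}$ is a sum of characters $\overline\epsilon^{\,a}$.

By \cite{FL}, tame inertia at $p$ acts on $\overline\psi$ by products of fundamental characters with exponents in $[-2h,2h]$. For large $p$, the $D'$-th power of such a product is a power of $\overline\epsilon$ only if the exponents are all equal. So we can take $|a|\leq2hD'$.

Each eigenvalue $\alpha$ of $\psi(\phi_0)$ therefore satisfies $\alpha^{D'}\equiv\epsilon(\phi_0)^a$ for such an $a$. Both sides lie in a finite set of algebraic numbers independent of $p$, so for large $p$ they are equal. Since $\alpha$ has weight $0$, it is a root of unity. By Lemma \ref{lem_frobenius}, $\psi$ is trivial on $T_p$, and so has finite image. This is a contradiction.
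\end{proof}

\section{A congruence relation}\label{sec_congruence}

Let $E$ be a Galois number field which splits $G$ and contains the reflex field. Let $T$ be a split maximal torus, $W$ the Weyl group, and $\Xi\subset X_*(T)$ the finite $W$-stable set generated by the Galois conjugates of $\pm\mu$.

Fix a prime $p\notin S$ not dividing $2|W|$, and an interior constituent $V$ of $H^i_c$. Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with residue field $k$. From now on $\LL$ denotes the sheaf attached to a stable $\cO$-lattice. Choose a maximal ideal $\ffrm$ of the unramified Hecke algebra such that $V$ occurs in the localization of $H^i_c$ at $\ffrm$. Choose a Hecke operator $T_0\notin\ffrm$ lying in every other maximal ideal in the support of the integral groups $H^*_c$ and $H^*$. We add to $S$ the prime $p$ and the primes involved in $T_0$.

A \emph{Taylor--Wiles prime} is a prime $q\notin S$ which splits in $E$ and satisfies $q\equiv1\bmod p$. We take $q^{1/2}\equiv1\bmod p$. The Iwahori--Hecke algebra of $G(\Q_q)$ over $k$ is then the group algebra $\cH=k[X_*(T)\rtimes W]$. The spherical Hecke algebra is $k[X_*(T)]^We_W$, where $e_W$ is the averaging idempotent. So $\ffrm$ determines the $W$-orbit of a character $s:X_*(T)\to k^\times$. (One finite extension of $k$ suffices for all $q$.)

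Let $W_s$ be the stabilizer of $s$. Choose $\xi\in X^*(T)^{W_s}$, depending only on $s$, which is orthogonal to a difference $\lambda-\lambda'$ of elements of $\Xi$ only when all of $X^*(T)^{W_s}$ is. In that case the sum of the $W_s$-translates of $\lambda-\lambda'$ is zero. Therefore
\begin{equation}\label{eq_xi}
\langle\xi,\lambda-\lambda'\rangle=0\ \Longrightarrow\ s(\lambda-\lambda')^{|W|}=1\qquad(\lambda,\lambda'\in\Xi).
\end{equation}
Conjugating $s$, we may assume $\xi$ dominant. Its stabilizer is the Weyl group $W_M\supset W_s$ of a standard Levi subgroup $M$, and $\xi$ extends to a character of $M$. Let $J\subset G(\Z_q)$ be the corresponding parahoric subgroup, and $\Delta_q$ the maximal $p$-power quotient of $\mathbb{F}_q^\times$. We obtain a character $\xi:J\to\Delta_q$, and so a local system of rank one $\cO[\Delta_q]$-modules at level $J$.

In the Hecke algebra of the character $\xi$ of the Iwahori subgroup, the Bernstein presentation (see \cite{Vig}) gives a subalgebra $\cO[X_*(T)]$. On a smooth representation in characteristic $0$, its eigenvalues are exponents of the normalized Jacquet module. Its $W_M$-invariants commute with the idempotent attached to $(J,\xi)$, which is integral because $p\nmid|W|$. So $\cO[X_*(T)]^{W_M}$ acts on cohomology at level $J$ with coefficients twisted by our local system. Let $\frn$ be its maximal ideal defined by $s$, and $\frn_0$ that of $k[X_*(T)]^W$. Let $e_M\in\cH$ be the idempotent of $W_M$.

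\begin{lemma}\label{lem_hecke}
\begin{enumerate}
\item For any finite-dimensional $\cH$-module $U$, the map $e_W:(e_MU)_\frn\to(e_WU)_{\frn_0}$ is an isomorphism.
\item There exists $f\in\cO[X_*(T)]^{W_M}$, not in $\frn$, such that $\overline fe_M\in\cH e_W\cH$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_s$ be the generalized $s$-eigenspace. Since $W_s\subset W_M$, projection identifies both sides in (1) with $U_s^{W_s}$, and the map becomes multiplication by $|W_M|/|W|$. For (2), let $U=\cH/\cH e_W\cH$. Applying (1) to $U/\frn_0U$ and using Nakayama's lemma gives $(e_MU)_\frn=0$.
\end{proof}

Let $Q$ be a finite set of Taylor--Wiles primes, and put $\Delta_Q=\prod_{q\in Q}\Delta_q$. Consider the complex computing compactly supported cohomology with level $J$ at each $q\in Q$ and coefficients $\LL\otimes\cO[\Delta_Q]$. Let $C_Q$ be the direct summand obtained by inverting $T_0$ and localizing at $\frn$ for each $q$. It is a perfect complex of $\cO[\Delta_Q]$-modules with an action of $\Gamma_\Q$. By (a) and tameness along the boundary, the action in the derived category is unramified outside $S\cup Q$. By Lemma \ref{lem_hecke}(1) and Nakayama's lemma, the trace maps give equivariant quasi-isomorphisms
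\begin{equation}\label{eq_control}
C_{Q'}\otimes^{\mathbf{L}}_{\cO[\Delta_{Q'}]}\cO[\Delta_Q]\cong C_Q\qquad(Q\subset Q').
\end{equation}
The same applies to ordinary and boundary cohomology, and we get an exact triangle $C_Q\to C'_Q\to C^\partial_Q\to C_Q[1]$.

Let $\phi_q\in\Gamma_{\Q_q}$ be a Frobenius lift, and $\iota_q$ an element of inertia generating its maximal pro-$p$ quotient. We view $\iota_q$ also as a generator of $\Delta_q$, by class field theory. (Changing sign conventions would replace $\xi$ or $\mu$ by its negative in what follows, with no effect on the argument.)

\begin{proposition}\label{prop_congruence}
Let $q\in Q$, and let $\chi$ be a character of $\Delta_Q$. Every constituent of $H^*(C_Q\otimes_\chi\Qp)|_{\Gamma_{\Q_q}}$ is a character $\alpha$ such that, for some $\lambda\in\Xi$,
\[ \alpha(\iota_q)=\chi(\iota_q)^{\langle\xi,\lambda\rangle}\quad\text{and}\quad\overline\alpha(\phi_q)=s(\lambda). \]
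\end{proposition}

The rest of this section is devoted to the proof. The scheme $\cY_{\Z_q}$ is a disjoint union indexed by the places of the reflex field above $q$. We treat one piece at a time, writing $\mu\in\Xi$ for its cocharacter and $Y_0$ for its geometric special fibre. Call a closed subset $Z\subset Y_0\times Y_0$ \emph{admissible} if the projections $p_1,p_2$ are proper and the two coordinates of each point lie in the same Newton stratum.

\begin{lemma}\label{lem_admissible}
If $Z$ is admissible, then its ordinary part is finite over the ordinary locus via either projection, and its non-ordinary part has dimension less than $d$.
\end{lemma}
\begin{proof}
Let $Y_b$ be a Newton stratum, with Newton point $\nu_b$, and let $\delta$ be half the sum of the positive roots. By \cite[Theorem 3.1]{Zhu}, the affine Deligne--Lusztig variety $X_\mu(b)$ has dimension
\[ e_b=\langle\delta,\mu-\nu_b\rangle-\tfrac12\operatorname{def}(b). \]
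Over perfect rings, apertures are the same as local shtukas of type $\mu$. By the smoothness in (b), the codimension of $Y_b$ is at least that of the $\sigma$-conjugacy class of $b$ in the double coset of $\mu$. By \cite[Theorem 2.23]{He}, this gives $\dim Y_b\leq e_b+\langle2\delta,\nu_b\rangle$.

We claim that a complete subvariety $F\subset Y_b$ has dimension at most $e_b$. On the perfection of its normalization, the trivializations of the isocrystal form a pro-\'etale $J_b(\Q_q)$-torsor \cite[Theorem I.2.1]{FS}, which reduces to a compact subgroup. The resulting profinite cover maps equivariantly to a quasi-compact subscheme of $X_\mu(b)$, on which an open subgroup acts trivially. So the perfection of some finite cover $F'$ of $F$ maps to $X_\mu(b)$.

Each fibre of this map is complete and lies over a single Ekedahl--Oort stratum. By (b) and Grothendieck--Messing theory for apertures \cite{GM}, the canonical bundle of $Y_0$ is pulled back from the stack of $G$-zips. It is therefore torsion on each Ekedahl--Oort stratum, since the automorphism group of a $G$-zip is an extension of a finite group by a unipotent one. It is also ample. So the fibres are finite, which proves the claim.

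The part of $Z$ over $Y_b$ thus has dimension at most $2e_b+\langle2\delta,\nu_b\rangle=d-\operatorname{def}(b)$. As $G$ is split, $\operatorname{def}(b)=0$ only if $b$ is the class of $\nu(q)$ for a cocharacter $\nu\leq\mu$. As $\mu$ is minuscule, $b$ is then ordinary, and $e_b=0$.
\end{proof}

Unions and composites of admissible sets are admissible, as are the graph of Frobenius and its transpose. So is the special fibre of the closure of a Hecke correspondence at $q$. Indeed, take the closure in the square of the compactification. Each point of its special fibre lifts to characteristic $0$, where the two coordinates have isomorphic $G(\Q_q)$-valued Galois representations. By (c), if one coordinate is integral then so is the other, and their isocrystals are then isomorphic.

For constructible complexes $\cP,\cP'$ of $\Z/p^m$-modules on $Y_0$, a \emph{correspondence} will mean an element of $\varinjlim_Z\Hom(p_1^*\cP,p_2^!\cP')$, where $Z$ runs over admissible sets. Correspondences can be composed, and they act on $H^*_c$. Taking the limit only over $Z$ of dimension less than $d$ defines the group of \emph{small} correspondences. It has three properties.
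\begin{itemize}
\item It is a cohomological functor in each variable.
\item Correspondences act on it on both sides, by Lemma \ref{lem_admissible}.
\item It vanishes if $\cP$ and $\cP'$ are lisse sheaves, since $p_2^!\cP'$ then lies in degrees at least $2(d-\dim Z)$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop_congruence}]
Put $\chi_q=\chi\circ\xi$. Let $\mathfrak{Z}$ be the ring of $W$-invariant regular functions on the variety of characters $\theta:T(\Q_q)\to\Qp^\times$ whose restriction to $T(\Z_q)$ is conjugate to $\chi_q$. This is a factor of the Bernstein centre, and it maps to the centre of the Hecke algebra of $(J,\chi_q)$. Let $\theta_\lambda$ be the character of the Weil group $W_{\Q_q}$ corresponding to $(\theta\circ\lambda)|\cdot|^{\pm d/2}$, the sign being fixed by the normalizations. For $a\in\Qp[W_{\Q_q}]$ put
\[ \Phi_a=\prod_{\lambda\in W\mu}(a-\theta_\lambda(a))\in\mathfrak{Z}[W_{\Q_q}]. \]

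It suffices to show that every $\Phi_a$ annihilates $H^*(C_Q\otimes_\chi\Qp)$. Indeed, since we have localized at $\frn$, the eigenvalues of $\mathfrak{Z}$ on this space are given by characters $\theta$ which extend $\chi_q$ and reduce to $s$. If a constituent of the generalized $\theta$-eigenspace were different from all the $\theta_\lambda$, we could choose $a$ acting on it as $1$ with all $\theta_\lambda(a)=0$.

Fix $a$, and multiply $\Phi=\Phi_a$ by a power of $p$ so that it is integral over a ring of integers $\cO'$ containing the values of $\chi$. Let $k'$ be the residue field, and fix $m\geq1$. Push forward to $Y$ the coefficient sheaf modulo $p^m$ at level $Q-\{q\}$. By (a), this gives a lisse sheaf $\cF$ on $\cY_{\Z_q}$. Let $\pi$ be the projection from level $J$ at $q$, and let $\cP=R\Psi(\cF\otimes\pi_*\chi_q)$ be the complex of nearby cycles on $Y_0$. Specialization of cohomological correspondences respects composition \cite{LZ}. So the Hecke algebra and $W_{\Q_q}$ act on $\cP$ by correspondences, compatibly with the map
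\begin{equation}\label{eq_nearby}
H^*_c(Y_0,\cP)\to H^*_c(Y_{\overline{\Q}_q},\cF\otimes\pi_*\chi_q).
\end{equation}

Filter $\cO'/p^m$ by powers of the maximal ideal. On each graded piece $\chi_q$ is trivial, and the operator $f$ of Lemma \ref{lem_hecke}(2) is a sum of operators factoring through the lisse sheaf $\cF\otimes k'$. For that sheaf the analogue of \eqref{eq_nearby} is an isomorphism, and there are no non-zero small correspondences. By d\'evissage, \eqref{eq_nearby} is an isomorphism after inverting $f$, and there is an integer $e$ such that $f^euf^e=0$ for every small correspondence $u$ on $\cP$. Since $f\notin\frn$ and $m$ is arbitrary, we are reduced to showing that $\Phi$ comes from a small correspondence.

Over the ordinary locus, $\Phi$ is a morphism $p_{2*}p_1^*\cP\to\cP$ with $p_1,p_2$ finite. On a dense open subset, $\cP$ is a lisse sheaf in degree $0$. It is therefore enough to show that $\Phi$ acts as zero on $\prod_yH^0(\cP_y)$, where $y$ runs over ordinary closed points. For then $\Phi$ vanishes away from a closed subset of dimension less than $d$, by Lemma \ref{lem_admissible}, and comes from that subset by excision.

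An element of this product is a collection of sections over the preimages of the Milnor fibres at ordinary points. Let $\mathcal{M}$ be the direct limit of the spaces of such collections of sections of $\cF$, over all levels at $q$. Hecke correspondences are finite over the ordinary locus, so they carry connected components of these preimages into one another. Thus $G(\Q_q)\times W_{\Q_q}$ acts on $\mathcal{M}$, compatibly with evaluation at $\overline{\Q}_q$-points. A section above $y$ is determined by its values above any one lift of $y$. By (d) we may take a special lift. Let $x$ be a point above it at infinite level, with torus $T_x$ and cocharacter $\mu_x$.

The Newton point of $y$ is the average of the $\Gamma_{\Q_q}$-conjugates of $\mu_x$. It has the same length as $\mu_x$ because $y$ is ordinary, so $\mu_x$ is defined over $\Q_q$. For $\varphi\in\mathcal{M}$, define a function on $G(\Q_q)$ by $\varphi_x(g)=\varphi(xg)$. By the reciprocity law, $W_{\Q_q}$ acts on these functions by left translation through $\mu_x:\Q_q^\times\to T_x(\Q_q)$.

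Let $N$ be the unipotent radical of the Hodge--Tate parabolic at $x$, which is one of the two parabolics attached to $\mu_x$. We claim that $\varphi_x$ is left invariant under $N(\Q_q)$. Let $\Pi\subset G(\Z_q)$ be the monodromy group of the tower over the Milnor fibre. The geometric Sen operator at $x$ takes values in $\operatorname{Lie}\Pi\otimes\mathbb{C}_q$, by functoriality. Its image is $\operatorname{Lie}N\otimes\mathbb{C}_q$, by \cite[\S4.2]{RC}. So $\Pi\cap N(\Q_q)$ is open in $N(\Q_q)$.

We have $\varphi_x(n)=\varphi_x(1)$ for all $n\in\Pi$ and all $\varphi\in\mathcal{M}$. Since $\mathcal{M}$ is stable under $G(\Q_q)$, every $\varphi_x$ is left invariant under $\Pi$. Since $\mathcal{M}$ is stable under $W_{\Q_q}$, every $\varphi_x$ is left invariant under the conjugates of $\Pi$ by powers of $\mu_x(q)$. These cover $N(\Q_q)$, proving the claim.

Finally, $\Phi$ annihilates the $(J,\chi_q)$-equivariant functions $N(\Q_q)\backslash G(\Q_q)\to\Qp$. Indeed, they lie in a representation parabolically induced from the centralizer of $\mu_x$. The Weil group acts through the Bernstein centre of this Levi subgroup, as one of the functions $\theta_\lambda$, and the Bernstein centre is compatible with parabolic induction. The same then holds for functions with values in $\cO'/p^m$, because these lift to $\cO'$: the character $\chi_q$ is trivial on pro-$q$ subgroups. This completes the proof.
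\end{proof}

\section{Families of Galois representations}\label{sec_families}

We now assume that $p>4h+2$ and that Proposition \ref{prop_crystalline} holds for $p$. Fix a non-principal ultrafilter on the positive integers. A \emph{Taylor--Wiles sequence} is a sequence $\bq=(q_N)$ of Taylor--Wiles primes tending $p$-adically to $1$ along the ultrafilter. The data $s,\xi$ are constant for almost all $N$ (in the sense of the ultrafilter).

Let $\bQ$ be a finite set of such sequences whose $N$-th terms are distinct and form a set $Q_N$. Let $\Gamma_N$ be the Galois group of the maximal extension of $\Q$ which is unramified outside $S\cup Q_N\cup\{\infty\}$ and has pro-$p$ inertia at $Q_N$. For each sequence of quotients of the $\Gamma_N$ of bounded order, the ultraproduct is a finite group. Let $\Gamma_\bQ$ be the inverse limit of these finite groups. It has the following properties.
\begin{itemize}
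\item $\Gamma_\emptyset=\Gamma_{\Q,S}$, by Hermite's theorem.
\item There are homomorphisms $D_v\to\Gamma_\bQ$, where $D_v=\Gamma_{\Q_v}$ for $v\in S\cup\{\infty\}$, and $D_\bq=\widehat{\Z}\times\Z_p$ for $\bq\in\bQ$. The generators $\phi_\bq,\iota_\bq$ of $D_\bq$ are the limits of $\phi_{q_N},\iota_{q_N}$.
\item If $\bQ\subset\bQ'$, then $\Gamma_\bQ$ is the quotient of $\Gamma_{\bQ'}$ by the closed normal subgroup generated by the $\iota_\bq$ with $\bq\notin\bQ$.
\item For a finite $p$-power torsion module $U$, $H^1(\Gamma_\bQ,U)$ is the ultraproduct of the $H^1(\Gamma_N,U)$. It is finite if the simple subquotients of $U$ come from $\Gamma_\emptyset$, since $|Q_N|$ is constant. This will be true of all the modules we use.
\end{itemize}

Let $\Lambda_\bQ=\cO[[t_\bq:\bq\in\bQ]]$, and map it to $\cO[\Delta_{Q_N}]$ by $1+t_\bq\mapsto\iota_{q_N}$. Represent $C_{Q_N}$ by a minimal complex. By \eqref{eq_control}, its ranks are independent of $N$, and inertia at $Q_N$ acts trivially modulo the maximal ideal, hence through a pro-$p$ group.

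Taking ultraproducts modulo open ideals of $\Lambda_\bQ$ and passing to the limit, we obtain a bounded complex $C_\bQ$ of finite free $\Lambda_\bQ$-modules, with a continuous action of $\Gamma_\bQ$ up to homotopy. In the same way we obtain an equivariant triangle $C_\bQ\to C'_\bQ\to C^\partial_\bQ\to C_\bQ[1]$. For $\bQ\subset\bQ'$, setting the new variables equal to zero takes the triangle for $\bQ'$ to that for $\bQ$.

Let $\bK_\bQ\supset\Qp$ be an algebraic closure of the fraction field of $\Lambda_\bQ$, and $\overline\Lambda_\bQ$ the integral closure of $\Lambda_\bQ$ in it. A constituent $\rho$ of $H^*(C_\bQ\otimes\bK_\bQ)$ is spanned by a finitely generated module over a finite extension of $\Lambda_\bQ$, on which $\Gamma_\bQ$ acts continuously. So its traces lie in $\overline\Lambda_\bQ$, and Lemma \ref{lem_specialize} defines $\rho_u$ for each $u:\overline\Lambda_\bQ[1/p]\to\Omega$.

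\begin{lemma}\label{lem_semicontinuity}
Let $C$ be any of the three complexes attached to $\bQ$.
\begin{enumerate}
\item If $\rho$ is a constituent of $H^l(C\otimes\bK_\bQ)$, then every constituent of $\rho_u$ occurs in $H^l(C\otimes_u\Omega)$.
\item A constituent of $H^*(C\otimes_u\Omega)$ which occurs in only one degree is contained in $\rho_u$ for some constituent $\rho$ of $H^*(C\otimes\bK_\bQ)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a valuation ring $\mathcal{V}$ of $\bK_\bQ$ centred at $\ker u$, with residue field $\kappa$. Then $H^l(C\otimes\mathcal{V})$ is finitely presented, its torsion-free quotient is a stable lattice, and $H^l(C\otimes\mathcal{V})\otimes\kappa$ injects into $H^l(C\otimes\kappa)$. This gives (1). Part (2) holds because alternating traces commute with specialization.
\end{proof}

\begin{definition}
A \emph{family through $V$} is a triple $(\bQ,o,\rho)$, where $o:\overline\Lambda_\bQ[1/p]\to\Qp$ is a $\Qp$-algebra homomorphism killing the $t_\bq$, and $\rho$ is a constituent of $H^*(C_\bQ\otimes\bK_\bQ)$ such that $\rho_o$ contains $V$.
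\end{definition}

The representation $V$ itself is a family, with $\bQ=\emptyset$.

Let $\mathcal{J}_h\subset\Z_p[[\Gamma_{\Q_p}]]$ be the annihilator of all crystalline representations with weights in $[-h,h]$. A finite module is killed by $\mathcal{J}_h$ if and only if it is a subquotient of a lattice in such a representation. By \cite{Liu}, a $p$-adic representation killed by $\mathcal{J}_h$ is crystalline with weights in $[-h,h]$.

\begin{proposition}\label{prop_family}
Let $(\bQ,o,\rho)$ be a family through $V$.
\begin{enumerate}
\item $\rho$ occurs only in degree $i$, and $\rho_o$ is a sum of constituents of $IH^i$.
\item $\mathcal{J}_{2h}$ annihilates $\rho\otimes\rho^\vee$.
\item For $\bq\in\bQ$, each constituent of $\rho|_{D_\bq}$ is a character $\alpha$ with $\alpha(\iota_\bq)=(1+t_\bq)^{\langle\xi,\lambda\rangle}$ and $\overline\alpha(\phi_\bq)=s(\lambda)$ for some $\lambda\in\Xi$.
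\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $\rho$ occurs in degree $l$. Since $V$ is interior, Lemma \ref{lem_semicontinuity} shows that $\rho$ does not occur in $C^\partial_\bQ$. It therefore occurs in $H^l(C'_\bQ\otimes\bK_\bQ)$. So each constituent of $\rho_o$ occurs in both $H^l_c$ and $H^l$, and is pure of weight $l+w$. The same reasoning shows that $V$ is pure of weight $i+w$. Thus $l=i$, and (1) follows from Proposition \ref{prop_pure}.

For the other parts we make an observation. Suppose that $y\in\Lambda_\bQ[[\Gamma_\bQ]]$ is the limit of elements $y_N$ which annihilate $H^*(C_{Q_N}\otimes_\chi\Qp)$ for all $\chi$. Then for every $\gamma$ the alternating trace of $y_N\gamma$ on $C_{Q_N}$ is zero, since an element of $\cO[\Delta_{Q_N}]$ is determined by its values at characters. So the alternating trace of $y\gamma$ on $C_\bQ$ is zero for all $\gamma\in\Gamma_\bQ$. By (1) and the density theorem, $\rho(y)=0$.

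By Proposition \ref{prop_crystalline}, this applies to $y\in\mathcal{J}_h$. The finite quotients of stable finitely generated modules spanning $\rho$ and $\rho^\vee$ are therefore subquotients of crystalline lattices with weights in $[-h,h]$. Taking tensor products gives (2).

For (3), let $e_a$ be the idempotent, a limit of polynomials in $\phi_\bq$, which projects onto the generalized eigenspaces with residual eigenvalue $a\in k^\times$. Let $n$ be the total rank of $C_\bQ$. By Proposition \ref{prop_congruence}, the observation applies to $1-\sum_ae_a$ and to each
\[ \Bigl(e_a\prod_{\lambda\in\Xi,\ s(\lambda)=a}\bigl(\iota_\bq-(1+t_\bq)^{\langle\xi,\lambda\rangle}\bigr)\Bigr)^n.\qedhere \]
\end{proof}

\section{The numerical coincidence}\label{sec_count}

Let $n=\dim H^*_c$, which is independent of $p$. Every family has dimension at most $n$, by Lemma \ref{lem_semicontinuity}. We assume from now on that $p$ is also large enough for Lemma \ref{lem_residual} to hold with $D=[E:\Q]\cdot n!\cdot|W|$.

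Choose a family $(\bQ,o,\rho)$ through $V$ for which $\dim\frh(\rho)$ is maximal. As in Lemma \ref{lem_specialize}, we take $\frh(\rho)$ to be defined over $\Qp$. Let $\frs\subset\frh(\rho)$ be a minimal $\Gamma_\bQ$-stable ideal. Let $\cG=\Aut(\frs)$, and let $r:\Gamma_\bQ\to\cG(\bK_\bQ)$ be the adjoint action.

\begin{theorem}\label{thm_count}
If $r_o$ has infinite image, then it is odd and regular.
\end{theorem}

We first move to a very general point. Take a countable subgroup of $\Gamma_\bQ$ whose image under $\rho$ is Zariski dense in the monodromy group. The traces of its elements generate a countable subring of $\overline\Lambda_\bQ$. By Baire's theorem there is a point $x:\overline\Lambda_\bQ[1/p]\to\Qp$, continuous on $\Lambda_\bQ$, which is injective on this subring. Then $\frh(\rho_x)=\frh(\rho)$, so the monodromy group of $r_x$ contains $\cG^\circ$. We regard $\frs$ as a $\Gamma_\bQ$-module via $r_x$. It is irreducible. We identify it with its dual using the Killing form.

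By Proposition \ref{prop_family}(2), $r_x$ and $r_o$ are crystalline with weights in $[-2h,2h]$. They have the same semisimplified reduction $\overline r$, hence the same Hodge--Tate weights \cite{FL}. They also have the same trace on $c$. So it suffices to prove the conclusions of Theorem \ref{thm_count} for $r_x$.

Let $m=\dim H^1(\Gamma_\bQ,\frs(1))$.

\begin{lemma}\label{lem_primes}
There exist $\gamma_1,\dots,\gamma_m\in\Gamma_\bQ$, acting trivially on $E(\mu_{p^\infty})$, such that:
\begin{enumerate}
\item $r_x(\gamma_l)$ lies in $\cG^\circ$, and its centralizer there is a maximal torus $\mathcal{T}_l$.
\item $\overline r(\gamma_l)$ has an eigenvalue which is not a $|W|$-th root of unity.
\item For any non-trivial cocharacters $\eta_l$ of the $\mathcal{T}_l$, the linear forms $z\mapsto\langle z(\gamma_l),d\eta_l\rangle$ on $H^1(\Gamma_\bQ,\frs(1))$ are independent.
\end{enumerate}
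\end{lemma}
\begin{proof}
By Proposition \ref{prop_family}, Lemma \ref{lem_residual} applies to a constituent of $r_o$. The order of $\pi_0(\cG)$ divides $n!$. Taking a power of the element given by that lemma, we find $\gamma_0\in\Gamma_\bQ$ which is trivial on $E(\mu_{p^\infty})$, maps to $\cG^\circ$, and satisfies (2).

Let $\Gamma'$ be the intersection of $\ker\epsilon$ with an open normal subgroup, small enough that all elements of $\gamma_0\Gamma'$ share these properties. It contains the commutators of an open subgroup, so $r_x(\Gamma')$ is Zariski dense in $\cG^\circ$.

Let $z$ be a cocycle with non-zero class. We claim that $(z,r_x)(\Gamma')$ is Zariski dense in $\frs\rtimes\cG^\circ$. Its closure meets $\frs$ in a $\Gamma_\bQ$-stable subspace, so in $\frs$ or $0$. In the second case the closure is reductive, so $z|_{\Gamma'}$ is a coboundary. As $\frs^{\Gamma'}=0$, inflation--restriction then shows that $z$ is a coboundary. This proves the claim, which applies equally to any smaller choice of $\Gamma'$.

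Fix a conjugacy class of non-trivial cocharacters. Consider the pairs $(v,g)\in\frs\rtimes\cG^\circ$ such that the centralizer of $g$ is a torus, and $\langle v,d\eta\rangle\neq0$ for each cocharacter $\eta$ of this torus in the given class. They form a non-empty Zariski open set. By the claim, its preimage in $\gamma_0\Gamma'$ is open and dense.

Now choose the $\gamma_l$ in turn. At each stage the forms already chosen have countably many possible common kernels. Take a non-zero $z$ in each, and apply Baire's theorem to the resulting countable collection of dense open subsets of $\gamma_0\Gamma'$.
\end{proof}

The representation $r_x$, a basis of cocycles, and the action on $E(\mu_{p^\infty})$ all factor through a quotient of $\Gamma_\bQ$ which is a countable limit of finite groups. Apply the Chebotarev density theorem to each $\Gamma_N$, with increasing precision along the ultrafilter. This gives Taylor--Wiles sequences $\bq_1,\dots,\bq_m$ such that $\phi_{\bq_l}$ and $\gamma_l$ have the same image in that quotient. Put $\bQ'=\bQ\cup\{\bq_1,\dots,\bq_m\}$, and abbreviate $t_l=t_{\bq_l}$, and similarly $\phi_l$, $\iota_l$. Let $\mathsf{L}$ be a sufficiently large finite extension of $\Q_p$.

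\begin{lemma}\label{lem_deformation}
There exist a local ring $R$ with residue field $\mathsf{L}$, finite over $\mathsf{L}[[t_1,\dots,t_m]]$ and of dimension $m$, and a continuous lift $r_R:\Gamma_{\bQ'}\to\cG(R)$ of $r_x$, such that:
\begin{enumerate}
\item Over each Artinian quotient of $R$, $r_R$ is crystalline at $p$.
\item For $\bq\in\bQ$, the characteristic polynomial of $r_R(\iota_\bq)$ has coefficients in $\mathsf{L}$.
\item For each $l$ there is a non-trivial cocharacter $\eta_l$ of $\mathcal{T}_l$ such that, after conjugation by an element congruent to $1$, we have $r_R(\phi_l)\in\mathcal{T}_l(R)$ and $r_R(\iota_l)=\eta_l(1+t_l)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $\Lambda_{\bQ'}\to\Lambda_\bQ$ to a map $u$ of integral closures. By Proposition \ref{prop_family}(1) and Lemma \ref{lem_semicontinuity}(2), there is a constituent $\rho'$ of $H^*(C_{\bQ'}\otimes\bK_{\bQ'})$ such that $\rho'_u$ contains $\rho$. Then $(\bQ',o\circ u,\rho')$ is a family through $V$, and we have
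\[ \frh(\rho)\twoheadleftarrow\frh(\rho'_u)\hookrightarrow\frh(\rho'). \]
By maximality, both maps are isomorphisms. So $\frs$ is also an ideal of $\frh(\rho')$, and the action $r':\Gamma_{\bQ'}\to\cG(\bK_{\bQ'})$ on it specializes to $r_x$ under $x\circ u$.

Choose $g_1,\dots,g_e\in\Gamma_{\bQ'}$ whose images under $r_x$ form a basis of $\End(\frs)$. Let $B$ be a normal domain finite over $\Lambda_{\bQ'}$, such that $B[1/p]$ contains the traces of $r'$ and the coordinates of the point $(r'(g_a))_a$ of $\cG^e/\!/\cG^\circ$. Let $\widehat B$ be the completed local ring of $B[1/p]$ at $x\circ u$. It is a domain of dimension $|\bQ'|$.

The tuple $(r_x(g_a))_a$ has closed orbit and trivial stabilizer. By Luna's slice theorem, $\cG^e\to\cG^e/\!/\cG^\circ$ is a $\cG^\circ$-torsor over a neighbourhood of its image. We can therefore conjugate $r'$, over an extension field, so that the $r'(g_a)$ lie in $\cG(\widehat B)$ and lift the $r_x(g_a)$. The matrix entries of $r'(\gamma)$ are fixed $\widehat B$-linear combinations of the $\tr r'(\gamma g_a)$. So $r'$ is now a continuous lift of $r_x$ to $\cG(\widehat B)$.

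Let $R$ be the quotient of $\widehat B$ by the elements $t_\bq-x(t_\bq)$ for $\bq\in\bQ$. Parts (1) and (2) follow from Proposition \ref{prop_family}.

For (3), conjugate $r'(\phi_l)$ into $\mathcal{T}_l(\widehat B)$. Then $r'(\iota_l)$ commutes with it and reduces to $1$, so lies in $\mathcal{T}_l(\widehat B)$ too. Each root $\beta$ gives a character of $D_{\bq_l}$ which is a ratio of two constituents of $\rho'|_{D_{\bq_l}}$. By Proposition \ref{prop_family}(3), there are $\lambda,\lambda'\in\Xi$ such that
\[ \beta(r'(\iota_l))=(1+t_l)^{\langle\xi,\lambda-\lambda'\rangle}, \]
and such that the corresponding eigenvalue of $\overline r(\phi_l)$ is $s(\lambda-\lambda')$. The exponents are additive in $\beta$, so they define a cocharacter $\eta_l$ of the adjoint torus $\mathcal{T}_l$. It is non-trivial by \eqref{eq_xi} and Lemma \ref{lem_primes}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_count}]
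Put $\Sigma=(S-\{p\})\cup\bQ$, and write $h^0_v=\dim H^0(D_v,\frs)$. We define local conditions $\cL_v\subset H^1(D_v,\frs)$ as follows. For $v\in\Sigma$, let $\cL_v=0$. At $p$, let $\cL_p=H^1_f$. If $e_0$ is the multiplicity of the Hodge--Tate weight $0$, then
\[ \dim\cL_p-h^0_p=\tfrac12(\dim\frs-e_0). \]
At $\bq_l$ we have $H^1(D_{\bq_l},\frs)=\Hom(D_{\bq_l},\operatorname{Lie}\mathcal{T}_l)$. Let $\cL_{\bq_l}$ consist of the homomorphisms sending $\iota_l$ to a multiple of $d\eta_l$. It has dimension $h^0_{\bq_l}+1$, and its annihilator consists of the $z$ with $z(\iota_l)=0$ and $\langle z(\phi_l),d\eta_l\rangle=0$.

A class in the dual Selmer group therefore comes from $H^1(\Gamma_\bQ,\frs(1))$, and is zero by Lemma \ref{lem_primes}(3). The Greenberg--Wiles formula \cite[Theorem 2.19]{DDT} now gives the dimension of the Selmer group in $H^1(\Gamma_{\bQ'},\frs)$:
\begin{equation}\label{eq_GW}
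h^1_\cL=m-\sum_{v\in\Sigma}h^0_v+\tfrac12(\dim\frs-e_0)-\dim\frs^{c}.
\end{equation}
To justify its use here, take a stable lattice $U\subset\frs$ and propagate the local conditions to $U/p^a$. For almost all $N$ this is a $\Gamma_N$-module, whose local and global $H^1$ agree with those for the $D_v$ and $\Gamma_{\bQ'}$. Apply the usual formula to it. The Selmer groups of $\frs/U$ and its dual are cofinitely generated, so dividing lengths by $a$ and letting $a\to\infty$ gives \eqref{eq_GW}.

Since $\frs^{\Gamma_{\bQ'}}=0$, the deformations of $r_x$ to Artinian local $\mathsf{L}$-algebras have a universal ring, with tangent space $H^1(\Gamma_{\bQ'},\frs)$. Let $R_0$ be its image in $R$. It contains $\tr r_R(\iota_l)$, which is a non-constant power series in $t_l$. So $R$ is finite over $R_0$, and $\dim R_0=m$.

The deformation over $R_0$ is crystalline at $p$ and satisfies Lemma \ref{lem_deformation}(2). It sends $\iota_l$ into the image of $\eta_l$, once $\phi_l$ is conjugated into $\mathcal{T}_l$. Indeed, all three conditions can be checked over $R$. So the tangent vectors of $R_0$ satisfy $\cL_p$ and each $\cL_{\bq_l}$.

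For $v\in\Sigma$, the restriction to $D_v$ is classified by a lifting ring $R_v$ of dimension at most $\dim\cG$. For $v\in S$ we take the universal lifting ring \cite[Theorem A]{BG}. For $v\in\bQ$ we take the completion of the scheme of commuting pairs in $\cG$ whose second member has a given characteristic polynomial. This scheme has dimension at most $\dim\cG$, because the second member lies in finitely many conjugacy classes.

Let $R_0^\square$ be obtained from $R_0$ by adding a frame at each $v\in\Sigma$. It has dimension $m+|\Sigma|\dim\cG$. It is an algebra over the completed tensor product of the $R_v$, and the tangent space of its closed fibre has dimension at most $h^1_\cL+\sum_{v\in\Sigma}h^0_v$. Hence $m\leq h^1_\cL+\sum_{v\in\Sigma}h^0_v$. Combining this with \eqref{eq_GW} and \eqref{eq_cartan}, we get
\[ \tfrac12(\dim\frs-\rank\frs)\leq\dim\frs^c\leq\tfrac12(\dim\frs-e_0). \]
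Since $e_0\geq\rank\frs$, both inequalities are equalities. So $r_x(c)$ is a Chevalley involution and $e_0=\rank\frs$.
\end{proof}

\section{Conjugate self-duality}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_B}]
By Proposition \ref{prop_reduction} and Lemma \ref{lem_generated}, it suffices to treat the interior constituents $V$ of finitely many standard quadruples. The conditions imposed on $p$ above depend only on these quadruples.

Take a maximal family $(\bQ,o,\rho)$ through $V$. Let $\frg$ be the sum of the minimal stable ideals of $\frh(\rho)$ on which $\rho_o$ acts with infinite image, and let $\psi$ be this action. Then $\frh(\rho_o)\subset\frg$, and $\frh(V)$ is an equivariant direct factor of $\frh(\rho_o)$. By Proposition \ref{prop_family}, $\psi$ is crystalline and is a sum of constituents of $\mathsf{E}_p$. By Theorem \ref{thm_count}, it is odd and regular. The centralizer of the Hodge--Tate cocharacter in $\frh(V)$ is then abelian, so it is a Cartan subalgebra. This proves (1).

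For (2), we use primes at which complex conjugation on the coefficients is induced by the local Galois group, as Patrikis and Taylor do in \cite{PT}. Let $F'$ be a Galois number field containing, for each of our quadruples, the field $F$ and the eigenvalues of the element $\phi_0$ of Lemma \ref{lem_frobenius}. Let $p$ be a large prime whose Frobenius class in $F'$ is that of $c$. Choose $\Qb\to\Qp$ so that some $\sigma\in\Gamma_{\Q_p}$ acts on $F'$ as $c$.

If $\nu$ is a weight of $T_p$ on $\mathsf{E}_p$, then so are ${}^\sigma\nu$ and $-\nu$. They take the same value on $\phi_0$, since $\nu(\phi_0)$ has absolute value $1$. By Lemma \ref{lem_frobenius}, $\sigma$ acts as $-1$ on $X^*(T_p)$.

Let $H$ be the monodromy group of $\psi$, viewed as a representation over $\Q_p$ by restriction of scalars. It is a quotient of $H_p$. The Hodge--Tate grading is stable under the semilinear action of $\sigma$, so the Hodge--Tate cocharacter satisfies ${}^\sigma\mu_{\mathrm{HT}}=\Ad(\psi(\sigma))^{-1}\mu_{\mathrm{HT}}$. Choose an $H^\circ$-conjugate $\mu'$ of $\mu_{\mathrm{HT}}$ in the image of $T_p$. Since $\psi(\sigma)\in\psi(c)H^\circ$, there exists $g\in\psi(c)H^\circ(\Qp)$ with $\Ad(g)\mu'={}^\sigma\mu'=-\mu'$.

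Thus $g$ normalizes the Cartan subalgebra $\mathfrak{t}=\frg^{\mu'}$. As $\psi$ is odd, $g$ acts on $\mathfrak{t}$ as $-w'$ for some $w'$ in the Weyl group of $\frg$. Now $w'$ fixes the regular cocharacter $\mu'$, so $w'=1$. Therefore $g$ acts as $-1$ on the Cartan subalgebra $\mathfrak{t}\cap\frh(V)$ of $\frh(V)$, and $\frh(V)$ is weakly odd. The last assertion of (2) is Lemma \ref{lem_selfdual}.
\end{proof}

\begin{proposition}\label{prop_transfer}
Let $(\rho_\lambda)$ be a compatible system, one member of which is of Shimura origin. Then $\frh(\rho_\lambda)$ is regular for all but finitely many $\lambda$, and weakly odd for all $\lambda$ above a set of primes of positive density.
\end{proposition}
\begin{proof}
By Propositions \ref{prop_reduction} and \ref{prop_pure}, the given member $\rho_{\lambda_0}$ is generated by $I_{\lambda_0}$, where $(I_\lambda)$ is the compatible system formed by the intersection cohomology of finitely many standard quadruples. The surjection $\frh(I_\lambda\oplus\Ind\rho_\lambda)\to\frh(I_\lambda)$ is then an isomorphism for $\lambda=\lambda_0$. The ranks of both sides are independent of $\lambda$, so it is always an isomorphism. Hence $\frh(\rho_\lambda)$ is an equivariant quotient of $\frh(I_\lambda)$, to which Theorem \ref{thm_B} applies.
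\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Write $\rho=\rho_{\lambda_0}$, and put $U_\lambda=\rho_\lambda^{\otimes n}\otimes(\det\rho_\lambda)^{-1}$. As $\rho$ is strongly irreducible, the monodromy group of $\Ind U_{\lambda_0}$ has semisimple Lie algebra. Its rank and semisimple rank are independent of $\lambda$, so the same holds for all $\lambda$.

Choose $\lambda$ for which $\frh(\rho_\lambda)$ is weakly odd. Then $U_\lambda^c$ and $U_\lambda^\vee$ are isomorphic on an open subgroup. By compatibility and the Chebotarev density theorem, this is also true at $\lambda_0$. So the formal characters of the $\frh(\rho)$-modules $\rho^c$ and $\rho^\vee$ have the same $n$-th power, and are therefore equal. We conclude by Lemma \ref{lem_selfdual}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_C}]
By Proposition \ref{prop_transfer}, we can choose $\ell$ such that $\frh(V_\ell A)$ is regular and weakly odd. Let $e$ be the degree of a maximal subfield of $\End(A')\otimes\Q$. By Faltings's theorem \cite{Fal83}, the constituents $U$ of $V_\ell A'$ on a small open subgroup are strongly irreducible of dimension $2\dim A'/e$.

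The Hodge--Tate cocharacter has at most two weights on $U$. Being regular, it is strictly dominant for some choice of positive roots. It then takes its extreme values only on the highest and lowest weight lines of $U$. So $\dim U\leq2$, and $e\geq\dim A'$.

Suppose finally that $A$ is an elliptic curve. The assertion is clear if $A$ has complex multiplication. Otherwise $V_\ell A$ is strongly irreducible, and the proof of Lemma \ref{lem_selfdual} gives $V_\ell A^c\cong V_\ell A\otimes\chi$ on an open subgroup. Taking determinants shows that $\chi^2=1$. By Faltings's theorem, $A^c$ and $A$ are isogenous over $\Qb$.
\end{proof}

\begin{thebibliography}{HLTT16}
\small
\bibitem[BST]{BST} B. Bakker, A. N. Shankar and J. Tsimerman. Integral canonical models of exceptional Shimura varieties. arXiv:2405.12392.
\bibitem[BG19]{BG} R. Bellovin and T. Gee. $G$-valued local deformation rings and global lifts. \emph{Algebra Number Theory} 13, 2019.
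\bibitem[CG18]{CG} F. Calegari and D. Geraghty. Modularity lifting beyond the Taylor--Wiles method. \emph{Invent. Math.} 211, 2018.
\bibitem[CHT08]{CHT} L. Clozel, M. Harris and R. Taylor. Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations. \emph{Publ. Math. IH\'ES} 108, 2008.
\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang. Igusa stacks and the cohomology of Shimura varieties, I and II. arXiv:2408.01348, arXiv:2603.24921.
\bibitem[DDT97]{DDT} H. Darmon, F. Diamond and R. Taylor. Fermat's last theorem. In \emph{Elliptic curves, modular forms \& Fermat's last theorem}. Int. Press, 1997.
\bibitem[Del79]{Del79} P. Deligne. Vari\'et\'es de Shimura. \emph{Proc. Sympos. Pure Math.} 33, Part 2, 1979.
\bibitem[Del80]{Del80} P. Deligne. La conjecture de Weil, II. \emph{Publ. Math. IH\'ES} 52, 1980.
\bibitem[EG]{EG} H. Esnault and M. Groechenig. Cristallinity of rigid flat connections revisited. arXiv:2309.15949.
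\bibitem[Fal83]{Fal83} G. Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. \emph{Invent. Math.} 73, 1983.
\bibitem[Fal89]{Fal89} G. Faltings. Crystalline cohomology and $p$-adic Galois-representations. In \emph{Algebraic analysis, geometry, and number theory}. Johns Hopkins Univ. Press, 1989.
\bibitem[FC90]{FC} G. Faltings and C.-L. Chai. \emph{Degeneration of abelian varieties}. Springer, 1990.
\bibitem[FS]{FS} L. Fargues and P. Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.
\bibitem[FL82]{FL} J.-M. Fontaine and G. Laffaille. Construction de repr\'esentations $p$-adiques. \emph{Ann. Sci. \'ENS} 15, 1982.
\bibitem[Fuj02]{Fuj} K. Fujiwara. Independence of $l$ for intersection cohomology (after Gabber). \emph{Adv. Stud. Pure Math.} 36, 2002.
\bibitem[GM]{GM} Z. Gardner and K. Madapusi. An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups. arXiv:2412.10226.
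\bibitem[HLTT16]{HLTT} M. Harris, K.-W. Lan, R. Taylor and J. Thorne. On the rigid cohomology of certain Shimura varieties. \emph{Res. Math. Sci.} 3, 2016.
\bibitem[He16]{He} X. He. Hecke algebras and $p$-adic groups. In \emph{Current developments in mathematics 2015}. Int. Press, 2016.
\bibitem[Hui13]{Hui} C. Y. Hui. Monodromy of Galois representations and equal-rank subalgebra equivalence. \emph{Math. Res. Lett.} 20, 2013.
\bibitem[HKKP]{HKKP} J. Huryn, K. S. Kedlaya, C. Klevdal and S. Patrikis. Compatibility of $F$-isocrystals on adjoint Shimura varieties. arXiv:2505.04492.
\bibitem[JT20]{JT} C. Johansson and J. A. Thorne. On subquotients of the \'etale cohomology of Shimura varieties. In \emph{Shimura varieties}, London Math. Soc. Lecture Note Ser. 457, 2020.
\bibitem[KSZ]{KSZ} M. Kisin, S. W. Shin and Y. Zhu. The stable trace formula for Shimura varieties of abelian type. arXiv:2110.05381.
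\bibitem[KP25]{KP} C. Klevdal and S. Patrikis. Compatibility of canonical $\ell$-adic local systems on adjoint Shimura varieties. \emph{Invent. Math.}, 2025.
\bibitem[Laf18]{Laf} V. Lafforgue. Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale. \emph{J. Amer. Math. Soc.} 31, 2018.
\bibitem[LP92]{LP} M. Larsen and R. Pink. On $\ell$-independence of algebraic monodromy groups in compatible systems of representations. \emph{Invent. Math.} 107, 1992.
\bibitem[Lee]{Lee} S. Y. Lee. Eichler--Shimura relations for Shimura varieties of Hodge type. arXiv:2006.11745.
\bibitem[Liu07]{Liu} T. Liu. Torsion $p$-adic Galois representations and a conjecture of Fontaine. \emph{Ann. Sci. \'ENS} 40, 2007.
\bibitem[LZ22]{LZ} Q. Lu and W. Zheng. Categorical traces and a relative Lefschetz--Verdier formula. \emph{Forum Math. Sigma} 10, 2022.
\bibitem[MY]{MY} K. Madapusi and A. Youcis. On canonicity for integral models of Shimura varieties with hyperspecial level. arXiv:2604.06442.
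\bibitem[Mil13]{Mil} J. S. Milne. Shimura varieties and moduli. In \emph{Handbook of moduli}, Vol. II. Int. Press, 2013.
\bibitem[Mor10]{Mor10} S. Morel. \emph{On the cohomology of certain noncompact Shimura varieties}. Ann. of Math. Stud. 173, 2010.
\bibitem[NT23]{NT} J. Newton and J. A. Thorne. Adjoint Selmer groups of automorphic Galois representations of unitary type. \emph{J. Eur. Math. Soc.} 25, 2023.
\bibitem[Pan22]{Pan} L. Pan. The Fontaine--Mazur conjecture in the residually reducible case. \emph{J. Amer. Math. Soc.} 35, 2022.
\bibitem[PT15]{PT} S. Patrikis and R. Taylor. Automorphy and irreducibility of some $l$-adic representations. \emph{Compos. Math.} 151, 2015.
\bibitem[PST]{PST} J. Pila, A. N. Shankar and J. Tsimerman. Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture. With an appendix by H. Esnault and M. Groechenig. arXiv:2109.08788.
\bibitem[Pin92]{Pin} R. Pink. On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification. \emph{Math. Ann.} 292, 1992.
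\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo. Locally analytic completed cohomology. arXiv:2209.01057.
\bibitem[Sch15]{Sch15} P. Scholze. On torsion in the cohomology of locally symmetric varieties. \emph{Ann. of Math.} 182, 2015.
\bibitem[Sch18]{Sch18} P. Scholze. On the $p$-adic cohomology of the Lubin--Tate tower. \emph{Ann. Sci. \'ENS} 51, 2018.
\bibitem[Tho12]{Tho} J. Thorne. On the automorphy of $l$-adic Galois representations with small residual image. \emph{J. Inst. Math. Jussieu} 11, 2012.
\bibitem[Vig16]{Vig} M.-F. Vign\'eras. The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group I. \emph{Compos. Math.} 152, 2016.
\bibitem[Vin96]{Vin} E. B. Vinberg. On invariants of a set of matrices. \emph{J. Lie Theory} 6, 1996.
\bibitem[Wed00]{Wed} T. Wedhorn. Congruence relations on some Shimura varieties. \emph{J. Reine Angew. Math.} 524, 2000.
\bibitem[Whi]{Whi} D. Whitmore. The Taylor--Wiles method for reductive groups. arXiv:2205.05062.
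\bibitem[Zhu17]{Zhu} X. Zhu. Affine Grassmannians and the geometric Satake in mixed characteristic. \emph{Ann. of Math.} 185, 2017.
\end{thebibliography}
\end{document}
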